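\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\ptl}{\partial}
\newcommand{\ct}{\operatorname{ct}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\sch}{\operatorname{sch}}
\newcommand{\Res}{\operatorname{Res}}
\begin{document}

\begin{center}
{\Large\bf Classification of the Unitary Vacuum Representations\\[4pt]
of the Two-Parameter $W_\infty$ Vertex Algebra}
\end{center}
\begin{center}
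Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The vertex algebras associated with differential operators on the circle deform into a two-parameter family $\W(c,\lambda)$, which interpolates the principal $W$-algebras of type $A$. We determine all parameters for which the simple quotient of $\W(c,\lambda)$ is unitary. The answer consists of the $W_N$ algebras with $c\geq N-1$ and of algebras attached to complex projective space, complex Euclidean space and the complex ball. For balls of dimension at least two the level must be an integer, which gives a second discrete series besides the minimal models. In particular, we determine all unitary simple $W_N$ algebras, for every $N$. These results are the analogues of the Friedan--Qiu--Shenker theorem on the central charges of unitary Virasoro algebras.
\end{abstract}

\section{Introduction}

Differential operators on the circle form a Lie algebra with an essentially unique central extension, called $W_{1+\infty}$. Kac and Radul [KR] found its unitary quasifinite highest weight modules. In particular, its vacuum representation is unitary exactly at the nonnegative integral levels. Frenkel, Kac, Radul and Wang [FKRW] identified the resulting vertex algebras with $W$-algebras of $gl_N$. Kac and Liberati [KL] solved the unitarity problem for the subalgebra $W_\infty$, which comes from the left ideal generated by $d/dt$. Xu [X] treated classical Lie algebras over left ideals of differential operators in a uniform way. He showed that their vacuum modules are irreducible at nonintegral levels, and that at integral levels they behave like those of the WZW models.

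The vacuum algebras of $W_\infty$ and of $W_{1+\infty}$ (with its Heisenberg factor removed) are two curves in a two-parameter family of vertex algebras. This family was studied by Gaberdiel and Gopakumar [GG], among others, and was constructed by Linshaw [L]. Under mild hypotheses, every vertex algebra with one generator in each of the weights $2,3,\dots,N$ is a quotient of a member of the family [L]. A basic problem is therefore to decide which members are unitary, since only these can be symmetries of unitary conformal field theories.

For the Virasoro algebra the corresponding problem was solved by Friedan, Qiu and Shenker [FQS] and Goddard, Kent and Olive [GKO]. Mizoguchi [M] applied the method of [FQS] to $W_N$ with $c<N-1$, and Arakawa, Creutzig and Linshaw [ACL] proved that the discrete series of $W_N$ is unitary. Carpi, Tanimoto and Weiner [CTW] proved that $W_3$ is unitary for $c\geq2$. Dixon, Peskin and Lykken [DPL] found the unitary noncompact parafermions. Further constraints for $c>N-1$ and for large $c$ were obtained in [ACHMP] and [Pe].

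In this paper we solve the problem for the whole family. Vector spaces are complex, $\N$ is the set of nonnegative integers, and ``generic'' means outside a countable set.

The vertex algebra $\W(c,\lambda)$ is generated by a Virasoro field $L(z)=\sum L_nz^{-n-2}$ of central charge $c$ and a primary field $W(z)=\sum W_nz^{-n-3}$, with
\begin{equation}\label{norm}
W_3W=\frac c3\one,\qquad W_1W_{-1}W=(31-16\lambda(c+2))W.
\end{equation}
Let $\W_{c,\lambda}$ be its simple quotient. This is one-dimensional if $c=0$, so we assume $c\neq0$. We call $\W_{c,\lambda}$ \emph{unitary} if it has a positive definite Hermitian form with $L_n^*=L_{-n}$ and $W_n^*=W_{-n}$. This is the usual notion of a unitary vertex operator algebra (see Section 2).

We need two parametrizations. The first is
\begin{equation}\label{nus}
c=(\nu-1)(1+\nu(\nu+1)s),\qquad \lambda^{-1}=(\nu-2)(4+\nu(\nu+2)s).
\end{equation}
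For an integer $\nu=N\geq3$ it describes the principal $W$-algebra $\W^\ell(sl_N)$, where $s=-(\ell+N-1)^2/(\ell+N)$. The second is
\begin{equation}\label{mk}
c=\frac{m(k-1)(2k+m+1)}{(k+m)(k+m+1)},\qquad
\lambda=\frac{(k+m)(k+m+1)}{(k-2)(k+2m)(3k+2m+2)}.
\end{equation}
For an integer $m\geq1$ it describes the commutant of $\widehat{gl}_m$ in the affine vertex algebra $V^k(sl_{m+1})$. The algebras $W_{1+\infty}$ and $W_\infty$ correspond to $s=0$ and $\lambda=0$, respectively.

\begin{theorem}\label{main}
Let $c,\lambda\in\C$ with $c\neq0$. Then $\W_{c,\lambda}$ is unitary if and only if one of the following holds:
\begin{enumerate}
\item[(a)] $(c,\lambda)$ is given by \eqref{nus} with an integer $\nu\geq3$ and a real $s\geq0$;
\item[(b)] $(c,\lambda)$ is given by \eqref{mk} with integers $m\geq1$ and $k\geq3$;
\item[(c)] $(c,\lambda)=(2m,0)$ with an integer $m\geq1$;
\item[(d)] $(c,\lambda)$ is given by \eqref{mk} with $m=1$ and a real $k<-2$;
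\item[(e)] $(c,\lambda)$ is given by \eqref{mk} with integers $m\geq2$ and $k\leq-2m-2$.
\end{enumerate}
\end{theorem}

Case (b) belongs to the projective space $SU(m+1)/U(m)$, and consists of the unitary $W_k$ minimal models. Case (c) is the limit $k=\infty$ and belongs to $\C^m$. Cases (d) and (e) belong to the ball $SU(m,1)/U(m)$. The level $k=-2m-1$ is also unitary, but it gives a point of (d).

\begin{theorem}\label{WN}
Let $N\geq3$ and $\ell\neq-N$. The simple principal $W$-algebra $\W_\ell(sl_N)$ is unitary if and only if its central charge satisfies
\[
c\geq N-1\qquad\mbox{or}\qquad c=(N-1)\left(1-\frac{N(N+1)}{n(n+1)}\right)\ \mbox{ for an integer }n\geq N.
\]
\end{theorem}

Unitarity in the cases (b), (c) and (d) was known, as was (a) for $\nu=3$ and for $s=0$. Our proof of (e) uses the signature argument of Frenkel, Garland and Zuckerman [FGZ]. Bj\"ornsson and Hwang [BH] applied this argument to noncompact Hermitian cosets, and integral levels already appear in their work. To our knowledge, the completeness of the list and the general case of (a) are new. We consider only vacuum representations.

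The main tool is the action of the affine Yangian of $gl_1$ on the vacuum module. Its description by plane partitions, and the resulting curves of null vectors, go back to Feigin, Jimbo, Miwa and Mukhin [FJMM] and Proch\'azka [Pr]. The basis of plane partitions can degenerate at rational parameters, which is where the discrete series lie. We therefore prove a factorization of the Gram matrix that remains valid there. We then follow its signature across curves of null vectors, in the spirit of [FQS].

Section 2 contains the general settings. In Section 3 we factor the Gram matrix. Section 4 proves that the listed algebras are unitary, and Section 5 proves that there are no others.

\section{General Frames}

In this section, we express unitarity in terms of Gram matrices and record a free field realization.

We use the following results from Sections 5, 7 and 8 of [L].
\begin{enumerate}
\item[(L1)] $\W(c,\lambda)$ is the specialization of a vertex algebra over $\C[c,\lambda]$ that is freely generated by $L$ and the fields $(W_{-1})^jW$, $j\in\N$. It satisfies \eqref{norm}, and has an automorphism $\omega$ with $\omega(L)=L$ and $\omega(W)=-W$.
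\item[(L2)] For $N\geq3$ and generic $\ell$, the algebra $\W^\ell(sl_N)$ is a quotient of $\W(c,\lambda)$, with parameters \eqref{nus} for $\nu=N$ and $s=-(\ell+N-1)^2/(\ell+N)$. In [L] this curve is written as $\lambda(N-2)(3N^2-N-2+c(N+2))=N^2-1$.
\item[(L3)] For $m\geq1$ and generic $k$, the commutant of $\widehat{gl}_m$ in $V^k(sl_{m+1})$ is a quotient of $\W(c,\lambda)$, with parameters \eqref{mk}.
\end{enumerate}

Twist the invariant bilinear form [Li] of $\W(c,\lambda)$ by $\omega$. This gives a symmetric bilinear form $(\cdot,\cdot)$ with $(\one,\one)=1$ and transposes $L_n^t=L_{-n}$, $W_n^t=W_{-n}$. Its radical is the maximal ideal. For a word $A$ in the operators $L_n,W_n$, let $\langle A\rangle$ be the coefficient of $\one$ in $A\one$. We call these numbers \emph{moments}. They are polynomials in $c$ and $\lambda$, and $(A\one,A'\one)=\langle A^tA'\rangle$.

A \emph{model} of $(c,\lambda)$ is a pair of fields $L,W$ of weights $2,3$ with the same moments, in an $\N$-graded vertex algebra whose weight zero subspace is $\C\one$. Since moments are continuous, a limit of models is a model.

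Let $\mathcal F_N$ be the Heisenberg vertex algebra generated by $a_1,\dots,a_N$, with $[a_{i,p},a_{j,q}]=p\delta_{i,j}\delta_{p+q,0}$. Products of these fields are normally ordered. Set
\[
J=\sum_ia_i,\qquad \bar a_i=a_i-\frac JN,\qquad \rho_i=\frac{N+1}2-i.
\]
For $h\in\C$ define
\begin{align}
L&=\frac12\sum_i\bar a_i^2+h\sum_i\rho_i\ptl\bar a_i,\label{freeL}\\
\widetilde W&=\frac16\sum_i\bar a_i^3+\frac h4\sum_{i<j}(\bar a_j\ptl\bar a_i-\bar a_i\ptl\bar a_j)
+\frac h2\sum_i\rho_i\bar a_i\ptl\bar a_i+\frac{h^2}4\sum_i\rho_i^2\ptl^2\bar a_i.\label{freeW}
\end{align}
If $h^2=(\ell+N-1)^2/(\ell+N)$, the Miura map embeds $\W^\ell(sl_N)$ into the algebra generated by the $\bar a_i$, with conformal vector \eqref{freeL}. Put $\beta_i=a_i-a_{i+1}$ and $T_i=\frac14\beta_i^2+\frac h2\ptl\beta_i$. For generic $\ell$, the image consists of the elements that lie, for each $i<N$, in the subalgebra generated by $T_i$ and the linear fields orthogonal to $\beta_i$ (see Chapter 15 of [FB], and [ACL]).

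\begin{lemma}\label{free}
Let $N\geq3$ and $8N\alpha^2=(N-2)(4-N(N+2)h^2)\neq0$. Then $L$ and $W=\widetilde W/\alpha$ lie in $\W^\ell(sl_N)$ and form a model of \eqref{nus} with $\nu=N$ and $s=-h^2$. For generic $h$ they are the images of $L,W$ under a surjection as in (L2).
\end{lemma}

\begin{proof}
The terms of $\widetilde W$ that involve $\beta_i$ add up to
\[
\tfrac12(\bar a_i+\bar a_{i+1})T_i+\tfrac h4(\rho_i+\rho_{i+1})\ptl T_i.
\]
So $\widetilde W\in\W^\ell(sl_N)$ for generic $\ell$, and by continuity for all $\ell\neq-N$. The automorphism $\bar a_i\mapsto-\bar a_{N+1-i}$ fixes $L$ and negates $\widetilde W$. It fixes all of $\W^\ell(sl_N)$ in weights at most two, so $\widetilde W$ is primary. Wick's formula gives
\[
\widetilde W_3\widetilde W=\frac{(N-1)(N-2)}{24N}\left(4-N(5N+6)h^2+N^2(N+1)(N+2)h^4\right)\one=\frac{\alpha^2c}3\one.
\]
The three terms come from the cubic, quadratic and linear parts of \eqref{freeW}. Thus for generic $h$, the field $\widetilde W/\alpha$ is the image of $W$ in (L2), up to a sign that can be changed by $\omega$. The remaining $h$ follow by continuity.
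\end{proof}

A moment with an odd number of factors $W_n$ vanishes. Hence the moments of these models are real when $h$ is real. The corresponding real points $(c,\lambda)$ are Zariski dense, so all moments lie in $\R[c,\lambda]$. The PBW basis given by (L1) consists of real combinations of the vectors $A\one$. Its Gram matrices are therefore real when $c$ and $\lambda$ are real.

\begin{lemma}\label{crit}
Let $c\neq0$. Then $\W_{c,\lambda}$ is unitary if and only if $c>0$, $\lambda\in\R$, and the Gram matrices of $\W(c,\lambda)$ are positive semidefinite in all weights. In this case either $\lambda=0$, or \eqref{nus} holds with real $\nu,s$ such that
\begin{equation}\label{domain}
\nu>1,\qquad \nu\neq2,\qquad s>-\frac1{\nu(\nu+1)}.
\end{equation}
\end{lemma}

\begin{proof}
A normalized Hermitian form with $L_n^*=L_{-n}$ and $W_n^*=W_{-n}$ takes the value $\langle A^tA'\rangle$ on $A\one,A'\one$. Conversely, if the moments are real, these values define a nondegenerate Hermitian form on $\W_{c,\lambda}$. The squared norms of $L$ and $W_{-1}W$ are $c/2$ and $(31-16\lambda(c+2))c/3$. This proves the first assertion.

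If $\lambda\neq0$, choose a real cubic $P(z)=-z^3+ez^2+e'$ with $P(1)=c$ and $P(2)=1/\lambda$. It has a real root $\nu>1$, and $\nu\neq2$. With $s=e'/\nu^3$ we have $P(z)=(\nu-z)(z^2+\nu sz+\nu^2s)$. This gives \eqref{nus}, and the bound on $s$ says that $c>0$.
\end{proof}

Suppose that $\W_{c,\lambda}$ is a unitary vertex operator algebra in the sense of [CKLW]. Its primary vectors of weight three form the line $\C W$. So $W_n^*=\zeta W_{-n}$ with $|\zeta|=1$, and positivity of $\|W\|^2=\zeta c/3$ forces $\zeta=1$. Conversely, an algebra with a positive definite form that is generated by Hermitian quasi-primary fields is unitary, by Chapter 5 of [CKLW]. So the two definitions agree.

\begin{lemma}\label{linalg}
\begin{enumerate}
\item[(i)] A continuous family of real symmetric or Hermitian matrices of constant rank over a connected set has constant signature.
\item[(ii)] Let $G(t)$ be a real analytic symmetric matrix, positive semidefinite for all real $t$ near $0$. Then its nonzero elementary divisors over the ring $\C\{t\}$ of convergent series are even powers of $t$.
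\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from continuity of eigenvalues. For (ii), note that $G(t)$ is congruent to a diagonal matrix over the discrete valuation ring $\R\{t\}$. The diagonal entries are nonnegative near $0$, so the nonzero ones vanish to even order.
\end{proof}

\section{Vacuum Representation and Plane Partitions}

In this section, we factor the Gram matrices after adjoining a Heisenberg field.

Let $\mathcal P$ be the set of $(h_1,h_2,h,\nu,\alpha)\in\C^5$ such that
\begin{equation}
h_1h_2=-1,\qquad h_1+h_2+h=0,\qquad 8\nu\alpha^2=(\nu-2)(4-\nu(\nu+2)h^2)\neq0.
\end{equation}
It is an unramified double cover of a Zariski open subset of the $(h_1,\nu)$-plane. We put $s=-h^2$ and define $(c,\lambda)$ by \eqref{nus}. Every point of \eqref{domain} arises in this way. Let $\mathcal P'$ be the subset where $h\neq0$. On $\mathcal P'$ we set $x=-h_1/h$, so that
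\begin{equation}
x(1-x)=1/s.
\end{equation}

Let $\mathcal H$ be the Heisenberg vertex algebra with $[J_p,J_q]=\nu p\delta_{p+q,0}$, and set $\M=\mathcal H\otimes\W(c,\lambda)$. Extend the bilinear form to $\M$ by $J_n^t=J_{-n}$. Let $G_d$ be its Gram matrix in the PBW basis of the weight space $\M_d$. For real $s$ and $\nu>0$ the form on $\mathcal H$ is positive definite. Hence $G_d\geq0$ if and only if the Gram matrices of $\W(c,\lambda)$ are positive semidefinite in all weights at most $d$.

A \emph{box} is an element $b=(i,j,l)$ of $\N^3$, and boxes are ordered coordinatewise. A \emph{plane partition} is a finite set of boxes that is closed under passing to smaller boxes. By (L1) and MacMahon's formula, $\dim\M_d$ is the number of plane partitions of size $d$. The smallest plane partition containing $b$ is the \emph{brick} $[b]=\{b'\mid b'\leq b\}$. Its size $|b|=(i+1)(j+1)(l+1)$ is the \emph{volume} of $b$. On $\mathcal P'$ we define the \emph{content}
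\begin{equation}\label{content}
\ct(b)=(ih_1+jh_2+lh)/h=l-j+(j-i)x,
\end{equation}
and we call $b$ \emph{resonant} if $\ct(b)=\nu$.

Let $\Lambda_d$ be the algebra of symmetric polynomials in $y_1,\dots,y_d$. For $g\in\Lambda_d$ and a plane partition $\pi$ of size $d$, let $g(\pi)$ be the value of $g$ on the multiset $\{h\ct(b)\mid b\in\pi\}$.

\begin{theorem}\label{factor}
At every point of $\mathcal P'$ the algebra $\Lambda_d$ acts on $\M_d$, by matrices that are regular on $\mathcal P'$, with the following properties.
\begin{enumerate}
\item[(i)] The joint eigenvalues, counted with multiplicity, are $g\mapsto g(\pi)$, where $\pi$ runs over the plane partitions of size $d$.
\item[(ii)] Let $T$ be the matrix of $\prod_{r=1}^d(\nu-y_r/h)$. Then $G_d=C_dT$, where $C_d$ is regular and invertible everywhere on $\mathcal P'$.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Step 1: the Yangian relations.} Let $\mathbb L=L+J^2/(2\nu)$ be the conformal vector of $\M$. Define the weight-preserving operator
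\begin{equation}\label{D}
D=\left(\frac{J^3}{6\nu^2}+\frac{JL}\nu+\alpha W\right)_0+\frac{\nu h}2\mathbb L_0-\frac h2\sum_{n>0}nJ_{-n}J_n.
\end{equation}
It is symmetric for the bilinear form. Set
\[
e_0=J_{-1},\qquad e_{j+1}=[D,e_j],\qquad f_0=J_1,\qquad f_{j+1}=[f_j,D],\qquad \psi_j=[f_0,e_j].
\]
Then $f_j=e_j^t$. For $F=\sum F_jy^j\in\C[y]$, write $e(F)=\sum F_je_j$. Put
\[
\Psi(z)=1-h\sum_{j\geq0}\psi_jz^{-j-1},\qquad
\varphi(z)=\frac{(z+h_1)(z+h_2)(z+h)}{(z-h_1)(z-h_2)(z-h)}.
\]
We claim that
\begin{equation}\label{Y}
[f_i,e_j]=\psi_{i+j},\qquad \Psi(z)\,e(F)=e(\varphi(z-y)F)\,\Psi(z),
\end{equation}
where $\varphi(z-y)$ is expanded in powers of $z^{-1}$.

Take $\nu=N$ and substitute \eqref{freeL} and \eqref{freeW} into \eqref{D}. On $\mathcal F_N$ we obtain
\begin{equation}\label{DN}
\begin{split}
D={}&\frac12\sum_i\sum_{p,q>0}(a_{i,-p}a_{i,-q}a_{i,p+q}+a_{i,-p-q}a_{i,p}a_{i,q})\\
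&+\sum_i\sum_{n>0}\Big(u_i-\frac{h(n-1)}2\Big)a_{i,-n}a_{i,n}-h\sum_{i<j}\sum_{n>0}n\,a_{j,-n}a_{i,n},
\end{split}
\end{equation}
with $u_i=(i-1)h$. Here we use a theorem of Schiffmann and Vasserot: \emph{for arbitrary constants $u_i$, the operators on $\mathcal F_N$ built as above from \eqref{DN} and $J_{\pm1}$ satisfy \eqref{Y}.} This is the action of their algebra $\mathbf{SH}^{\mathbf c}$ on a tensor product of $N$ Fock spaces. See Sections 1 and 7 of [SV] and Chapter 14 of [MO], and see [T] and [Pr] for this form of the relations.

For generic $h$, the surjection $\M\to\mathcal H\otimes\W^\ell(sl_N)\subset\mathcal F_N$ is injective in weights at most $N$, by a count of dimensions. Each matrix entry of \eqref{Y} on $\M$ is an identity between regular functions on $\mathcal P$. It holds for all large integers $\nu$ and generic $h$. These points are Zariski dense, which proves the claim.

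\emph{Step 2: the action of $\Lambda_d$.} From now on $h\neq0$. Let $P_d=\C[y_1,\dots,y_d]$ and define
\[
\xi:P_d\to\M_d,\qquad \xi(y_1^{j_1}\cdots y_d^{j_d})=e_{j_d}\cdots e_{j_1}\one.
\]
Since $D$ vanishes on $\M_0$ and $\M_1$, we have $\Psi(z)\one=(1-\nu h/z)\one$. Hence
\begin{align}
D\,\xi(F)&=\xi\big((y_1+\cdots+y_d)F\big),\label{Dxi}\\
\Psi(z)\,\xi(F)&=\xi\Big(\frac{z-\nu h}z\prod_{r=1}^d\varphi(z-y_r)\,F\Big),\label{Psixi}\\
f_j\,\xi(F)&=\sum_{r=1}^d\xi\Big(\Res_{y_r}\,y_r^{j-1}(\nu-y_r/h)\prod_{t<r}\varphi(y_r-y_t)\,F\Big).\label{fxi}
\end{align}
In \eqref{fxi} we expand in descending powers of $y_r$ and renumber the remaining variables.

The sum $\M'$ of the images of the maps $\xi$ is thus a graded subspace stable under $D$ and $J_{\pm1}$. By \eqref{D} we have $[D,J_n]\in-n\mathbb L_n+\C J_n$. So $\M'$ is stable under $\mathbb L_{\pm1}$, hence under all $J_n$, and hence under all $\mathbb L_n$ and $L_n$. Since $\alpha\neq0$, formula \eqref{D} shows that it is stable under $W_0$. As $[L_n,W_0]=2nW_n$, we get $\M'=\M$. So $\xi$ is surjective.

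The coefficient of $z^{-j-3}$ in $\log\prod_r\varphi(z-y_r)$ is $-h(j+1)(j+2)\sum_ry_r^j$ plus a combination of lower power sums. These coefficients generate $\Lambda_d$. By \eqref{Psixi}, the rule $g\cdot\xi(F)=\xi(gF)$ therefore defines an action of $\Lambda_d$ that is regular on $\mathcal P'$.

\emph{Step 3: proof of (i).} Characteristic polynomials are continuous, so we may assume that $1,x,\nu$ are linearly independent over $\Q$. Then no box is resonant, and two elements of $\Z^3$ have the same content only if they differ by a multiple of $\delta=(1,1,1)$. In particular, a plane partition is determined by its multiset of contents. By a count of dimensions, it suffices to show that every plane partition gives a joint eigenvalue. We use induction on the size. Suppose that we have eigenbases $\{w_\pi\}$ in weights at most $d$. Let $|\pi|=d$, and let $b$ be a box that can be added to $\pi$.

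The eigenvalue of $\Psi(z)$ on $w_\pi$ is
\[
\Psi_\pi(z)=\frac{z-\nu h}z\prod_{b'\in\pi}\varphi(z-h\ct(b')).
\]
We show that it has a pole at $z_0=h\ct(b)$. Let $\epsilon_1,\epsilon_2,\epsilon_3$ be the unit vectors. Let $\mu$ be the least coordinate of $b$, and let $\kappa$ be the number of coordinates equal to $\mu$. Poles at $z_0$ come from the boxes of $\pi$ of the form $b-\epsilon_i-t\delta$. These are exactly the ones in $\N^3$ with $t\geq0$, and there are $3\mu+3-\kappa$ of them. Zeros come from the boxes $b+\epsilon_i-t\delta\in\N^3$ with $t\geq1$, and there are $3\mu+\delta_{\kappa,1}$ of them. The factor $1/z$ gives one more pole if $\kappa=3$. In all cases the pole has order one.

An element $g\in\Lambda_{d+1}$ sends $e(F)w_\pi$ to $e(g(\pi,y)F)w_\pi$. Hence the space $\{e(F)w_\pi\mid F\in\C[y]\}$ is a finite-dimensional quotient of the $\C[y]$-module $\C[y]$. Put $e(z)=\sum e_jz^{-j-1}$. Then $e(z)w_\pi$ is a rational function, equal to the sum of its polar parts. Its polar part at a point $y_0$ lies in the generalized eigenspace of $g\mapsto g(\pi,y_0)$. Now
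\[
h^{-1}(1-\Psi_\pi(z))\,w_\pi=f_0\,e(z)w_\pi-e(z)f_0w_\pi.
\]
Apply the preceding remark in weight $d-1$. It shows that the $w_\pi$-component of the last term has poles only at the numbers $h\ct(b')$, with $b'$ removable from $\pi$. None of these is $z_0$, because the box $b-t\delta$ with $t\geq1$ lies below $b-t\delta+\epsilon_1\in\pi$. So $e(z)w_\pi$ has a pole at $z_0$, and $\pi\cup\{b\}$ gives a joint eigenvalue.

\emph{Step 4: the form is nondegenerate if $\nu\notin\Q+\Q x$.} Suppose that the radical $R$ of the form on $\M$ is nonzero, and let $R_d$ be its lowest nonzero weight space. Then $d>0$, the space $R_d$ lies in $\one\otimes\W(c,\lambda)$, and it is killed by $J_n$ and $L_n$ for $n>0$. So $D=\alpha W_0+\nu hd/2$ on $R_d$. The automorphism $\omega$ preserves $R_d$ and anticommutes with $W_0$, so $W_0$ has trace zero on $R_d$. Thus $\nu hd/2$ is an average of eigenvalues of $D$. By (i) and \eqref{Dxi} these lie in $h(\Z+\Z x)$. Hence $\nu\in\Q+\Q x$.

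\emph{Step 5: proof of (ii).} Applying \eqref{fxi} $d$ times gives
\begin{equation}\label{gamma}
(\xi(F'),\xi(F))=\gamma\Big(F',\prod_r(\nu-y_r/h)\,F\Big).
\end{equation}
Here $\gamma$ is a bilinear form on $P_d$ that depends polynomially on $h_1,h_2,h$ and does not depend on $\nu$ or $\alpha$.

Fix $h_1$, and regard the right side of \eqref{gamma} as a polynomial in $\nu$. Its leading coefficient is $\gamma$. So $\gamma$ is symmetric and has rank at most $\dim\M_d$. Taking $\nu\notin\Q+\Q x$ and using Step 4, we see that the rank equals $\dim\M_d$. This holds for every $h_1$ with $h\neq0$.

At a point where $G_d$ is invertible, \eqref{gamma} shows that the radical of $\gamma$ lies in $\ker\xi$. The two spaces are then equal, since they have the same codimension. Now take any point of $\mathcal P'$, and choose $F_i\in P_d$ such that the $\xi(F_i)$ form a basis near that point. For $F\in P_d$ write $\xi(F)=\sum\sigma_i\xi(F_i)$, with regular functions $\sigma_i$. The identity $\gamma(\cdot,F)=\sum\sigma_i\gamma(\cdot,F_i)$ holds on a dense set, and hence throughout a neighborhood. So $\gamma$ descends to a regular family of forms on $\M_d$, each of full rank. Let $C_d$ be its Gram matrix. Then \eqref{gamma} says that $G_d=C_dT$.
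\end{proof}

Let $r_d$ be the number of plane partitions of size $d$ that contain no resonant box.

\begin{corollary}\label{rank}
Assume $s\neq0$.
\begin{enumerate}
\item[(i)] $G_d$ is invertible if and only if no box of volume at most $d$ is resonant.
\item[(ii)] Suppose that $r_d$ is constant on a set $\Sigma$ of parameters in which the points with $x\notin\Q$ are dense. Then $G_d$ has rank $r_d$ everywhere on $\Sigma$.
\end{enumerate}
\end{corollary}

\begin{proof}
The eigenvalues of $T$ are the numbers $\prod_{b\in\pi}(\nu-\ct(b))$. This proves (i), and shows that the rank of $G_d$ is at least $r_d$. If $x\notin\Q$, the joint eigenvalues of $\Lambda_d$ are distinct. Then $T$ is diagonalizable and the rank equals $r_d$. Since the rank cannot increase in a limit, (ii) follows.
\end{proof}

It remains to treat $s=0$, which is the case of $W_{1+\infty}$. The next lemma is contained in [KR] and [FKRW], and we include a proof in our settings. Let $p_N(d)$ be the number of plane partitions of size $d$ not containing $(0,0,N)$. By MacMahon's formula,
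\begin{equation}\label{mac}
\sum_dp_N(d)q^d=\prod_{j=1}^N\prod_{n\geq j}(1-q^n)^{-1}.
\end{equation}

\begin{lemma}\label{zero}
Let $s=0$. If $\nu=N\geq3$ is an integer, then $G_d$ is positive semidefinite of rank at least $p_N(d)$. If $\nu\notin\Z$, then $G_d$ is invertible.
\end{lemma}

\begin{proof}
For $h=0$ the fields $J,L,W$ of Lemma \ref{free} are Hermitian for the positive definite form on $\mathcal F_N$. So $G_d\geq0$, and its rank is the dimension in weight $d$ of the subalgebra that they generate. This subalgebra contains $S_r=\sum_ia_i^r$ for $r\leq3$.

Filter $\mathcal F_N$ by polynomial degree. The mode $(S_3)_{-1}$ sends a vector of weight $r$ with leading term $S_r$ to one with leading term $3rS_{r+1}$. So all of $S_1,\dots,S_N$ occur as leading terms. Their Jacobian is nonzero, so they and their derivatives are algebraically independent. The bound on the rank follows from \eqref{mac}.

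In particular, $\det G_d$ is nonzero for $h=0$ and large integers $\nu$. Its zero set in $\mathcal P$ is therefore a union of curves, none of which lies in $h=0$. By Corollary \ref{rank}, each lies in the closure of a set $\nu=\ct(b)$. Since $x\to\infty$ as $h\to0$, formula \eqref{content} shows that such a closure meets $h=0$ only at integral $\nu$.
\end{proof}

\section{Unitary Vacuum Representations}

In this section, we prove unitarity in the cases (a)--(e) of Theorem \ref{main}.

If $s>0$, then $0<\operatorname{Re}x<1$. Since $\ct(i,j,l)=l-ix-j(1-x)$, we get:
\begin{equation}\label{height}
\mbox{if $s>0$, $\nu\in\R$ and $(i,j,l)$ is resonant, then $l\geq\nu$.}
\end{equation}

\begin{proposition}\label{propa}
Let $\nu=N\geq3$ be an integer and $s\geq0$. Then $\W_{c,\lambda}$ is unitary, and it is isomorphic to $\W^\ell(sl_N)$.
\end{proposition}

\begin{proof}
Let $s>0$. The box $(0,0,N)$ is resonant, and by \eqref{height} every resonant box lies above it. So $r_d=p_N(d)$, and this is the rank of $G_d$ by Corollary \ref{rank}. At $s=0$ the rank cannot be larger. By Lemma \ref{zero} it is the same there, and $G_d\geq0$. Lemma \ref{linalg}(i) now gives $G_d\geq0$ for all $s\geq0$.

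The series \eqref{mac} is the character of $\mathcal H\otimes\W^\ell(sl_N)$. So the matrix of moments of the model in Lemma \ref{free} has, in each weight, rank equal to the dimension of $\W^\ell(sl_N)$. Hence $L$ and $W$ generate $\W^\ell(sl_N)$, and this algebra is $\W_{c,\lambda}$.
\end{proof}

Now fix $m\geq1$. Write
\[
\mathfrak g=sl_{m+1}=\mathfrak k\oplus\mathfrak p,\qquad
\mathfrak k=\mathfrak s\oplus\mathfrak z\cong gl_m,\qquad
\mathfrak p=\C^m\oplus(\C^m)^*,
\]
where $\mathfrak s=sl_m$ and $\mathfrak z$ is the center of $\mathfrak k$. For a subspace $\mathfrak a\subset\mathfrak g$, put $\mathfrak a_-=t^{-1}\mathfrak a[t^{-1}]$.

For real $k\neq0$ let $V^k=V^k(\mathfrak g)$. We divide its generators by $\sqrt{|k|}$ and identify $V^k$ with the symmetric algebra $S(\mathfrak g_-)$ by symmetrization. The family then extends continuously to $k=\pm\infty$, where $V^k$ is a Heisenberg vertex algebra. Let $U^k$ be the commutant of the $\mathfrak k$-currents in $V^k$.

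For $X\in\mathfrak g$ let $X^\dagger$ be the conjugate transpose, except that for $k<0$ we change its sign on $\mathfrak p$. Then $V^k$ has a normalized invariant Hermitian form with $X_n^*=(X^\dagger)_{-n}$. For a positive integer $k$ it is positive semidefinite, and its radical starts in weight $k+1$ [K]. For $k=+\infty$ it is positive definite.

For $-\infty\leq k<-m-1$ the form is nondegenerate. This is clear at $-\infty$. For finite $k$, the lowest weight space of a nonzero radical would be killed by $t\mathfrak g[t]$. Its weight would then be nonpositive by the Sugawara formula, which is impossible.

\begin{lemma}\label{coset}
Let $k\geq3$ be an integer, or $k=+\infty$, or let $k<-2m$ be real. Then $U^k$ contains a model of \eqref{mk}, where for $k=+\infty$ we read \eqref{mk} as $(2m,0)$. If the Hermitian form is positive semidefinite on $U^k$, then $\W_{c,\lambda}$ is unitary.
\end{lemma}

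\begin{proof}
The difference $L$ of the Sugawara vectors of $\mathfrak g$ and $\mathfrak k$ is continuous near the given $k$, and $c>0$. Let $Z$ be the Sugawara weight operator of $\mathfrak k$, acting on the $\mathfrak k$-invariant vectors of weight three.

The $\widehat{\mathfrak k}$-module $V^k$ has a filtration whose quotients are induced from the $\mathfrak k$-constituents of $S(\mathfrak p_-)$. Only those with trivial action of $\mathfrak z$ contribute invariants. In weights $0,1,2$ these are $\C$, $0$ and $\C\oplus\mathfrak s$. In weight three, $S(\mathfrak p_-)$ has a two-dimensional space of invariants. So $Z$ has the eigenvalue $0$ twice, and its other eigenvalues are among $3$, $1$ and $1+m/(k+m)$. As $k\neq-2m$, the generalized kernel $E$ of $Z$ is a plane depending continuously on $k$.

By (L3), for generic $k$ the plane $E$ is the weight three subspace of $U^k$, spanned by $\ptl L$ and $W$. So $E\subset U^k$ also at the given $k$. The invariant bilinear form of $V^k$ is nondegenerate in weight three, and $Z$ is symmetric. Hence this form is nondegenerate on $E$. Since $c\neq0$, the line in $E$ orthogonal to $\ptl L$ is not isotropic. It is spanned by a vector $W$ with $W_3W=(c/3)\one$, which we can choose continuously near the given $k$. The pair $L,W$ is a limit of models, and hence a model.

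The line $\C W$ consists of the primary vectors in $E$. It is therefore stable under the antilinear automorphism induced by $X\mapsto-X^\dagger$. So $W_n^*=\zeta W_{-n}$ with $|\zeta|=1$. If the form is positive semidefinite on $U^k$, then $\zeta c/3\geq0$ and $\zeta=1$. The matrix of moments $\langle A^tA'\rangle$ is then positive semidefinite.
\end{proof}

This proves unitarity in the cases (b) and (c). The next proposition gives (d) and (e). Its proof follows the method of [FGZ] and [BH].

\begin{proposition}\label{propd}
Suppose that $m=1$ and $k<-2$ is real, or that $m\geq2$ and $k<-2m$ is an integer. Then the Hermitian form is positive semidefinite on $U^k$.
\end{proposition}

\begin{proof}
Let $Y$ be a graded $SU(m)$-module with finite-dimensional pieces and a nondegenerate invariant Hermitian form. Decompose it invariantly and orthogonally into a positive part $Y^+$ and a negative part $Y^-$. Set $\sch Y=\ch Y^+-\ch Y^-$, a power series in $q$ depending on $g\in SU(m)$. This signature character is multiplicative, and it is constant in continuous nondegenerate families. Put
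\[
\Delta_\pm=\prod_{n>0}\det\nolimits_{\mathfrak s}(1\pm q^ng).
\]

Let $V'$ be the commutant of the $\mathfrak z$-current in $V^k$. The $\mathfrak z$-invariant part of $V^k$ is the tensor product of $V'$ with a Heisenberg algebra of rank one. At $k=-\infty$, the generators in $\mathfrak k_-$ have negative norm and those in $\mathfrak p_-$ have positive norm. The form is nondegenerate on the interval $[-\infty,k]$. Hence
\begin{equation}\label{sch}
\ch V'=\ch S(\mathfrak p_-)^{\mathfrak z}\,/\Delta_-,\qquad
\sch V'=\ch S(\mathfrak p_-)^{\mathfrak z}\,/\Delta_+.
\end{equation}
If $m=1$, then $\Delta_\pm=1$ and $V'=U^k$, so we are done.

Let $m\geq2$. Let $I$ be the integrable vacuum module of $\widehat{\mathfrak s}$ at the positive integral level $-k-2m$, with its positive definite form. Then $V'\otimes I$ has level $-2m$. So we can form the relative semi-infinite complex [FGZ]
\[
\mathcal C=(V'\otimes I\otimes\Gamma)^{\mathfrak s}.
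\]
Here $\Gamma$ is the exterior algebra on the ghosts $\mathsf b_{a,-n}$ and $\mathsf c^a_{-n}$ with $n>0$, of degrees $-1$ and $1$. The index $a$ labels a basis $X_a$ of $su(m)$, with real structure constants $\tau_{ab}^e$. The differential is
\[
Q=\sum X_{a,n}\mathsf c^a_{-n}-\frac12\sum\tau_{ab}^e:\mathsf c^a_{-p}\mathsf c^b_{-r}\mathsf b_{e,p+r}:,
\]
where terms containing a zero mode are omitted. The complex is finite-dimensional in each weight. Give $\Gamma$ the Hermitian form with $(\mathsf b_{a,n})^*=\mathsf b_{a,-n}$ and $(\mathsf c^a_n)^*=\mathsf c^a_{-n}$. The resulting form on $\mathcal C$ is nondegenerate, it pairs degree $i$ with degree $-i$, and $Q^*=-Q$.

The cohomology is concentrated in degree zero. This is the vanishing theorem of [FGZ], whose proof we recall. Write $Q=Q'+Q''$, where $Q'$ raises the number of $\mathsf c$'s by one and $Q''$ lowers the number of $\mathsf b$'s by one. Then $Q''$ is the boundary operator for the homology of $\mathfrak s_-$ with coefficients in $V'\otimes I\otimes\bigwedge(\mathsf c)$. The module $V'$ is a graded direct summand of $V^k$, so it is free over $U(\mathfrak s_-)$, and so is the coefficient module. Its higher homology therefore vanishes, and $H^i(\mathcal C)=0$ for $i<0$. By duality, $H^i(\mathcal C)=0$ for $i>0$.

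The form on the span of the $\mathsf b_{a,-n}\one$ and $\mathsf c^a_{-n}\one$ is hyperbolic. So $\sch\Gamma=\Delta_+\Delta_-$, while the supercharacter of $\Gamma$ is $\Delta_-^2$. By \eqref{sch}, the graded signature and the graded Euler characteristic of $\mathcal C$ are both equal to
\[
\int_{SU(m)}\ch S(\mathfrak p_-)^{\mathfrak z}\,\ch I\;\Delta_-\,dg.
\]
Both are unchanged on passing to cohomology. For the signature, this holds because $\operatorname{im}Q$ is isotropic with orthogonal space $\ker Q$. So the signature of $H^0(\mathcal C)$ equals its dimension in each weight, and its form is positive definite.

Finally, for $w\in U^k$ the vector $w\otimes\one\otimes\one$ is a cocycle with the same norm as $w$. This norm is therefore nonnegative.
\end{proof}

\section{Non-Unitary Vacuum Representations}

In this section, we exclude all other parameters and complete the proofs of the two theorems.

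Both \eqref{nus} and \eqref{mk} have the form $c=\prod_{i=1}^3(\nu_i-1)$ and $\lambda^{-1}=\prod_{i=1}^3(\nu_i-2)$. The respective triples $(\nu_1,\nu_2,\nu_3)$ are
\begin{equation}\label{triples}
\left(\nu,\,-\frac\nu x,\,-\frac\nu{1-x}\right)\qquad\mbox{and}\qquad
\left(k,\,\frac k{k+m},\,-\frac k{k+m+1}\right).
\end{equation}
We introduce two systems of real coordinates $(u,v)$, and in each of them two increasing sequences of boxes. In both systems $n=u+v$.
\[
\begin{array}{c|c|c|c|c|c|c}
&\mbox{quadrant}&\nu&x&(m,k)&\ba_p&\bb_q\\ \hline
\mathrm I&u>2,\ v>0&u&-n&(v,u)&(0,0,p)&(q+1,q,0)\\
\mathrm{II}&u>1,\ v>1&1+u/n&1/n&(u,-2u-v)&(0,p,p+1)&(q,0,2)
\end{array}
\]
For the indicated $(m,k)$, the triples \eqref{triples} agree up to order. Thus the integral points of the quadrants I and II are exactly the cases (b) and (e) of Theorem \ref{main}, and they are unitary by Section 4. By \eqref{content},
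\begin{equation}\label{walls}
\ct(\ba_p)-\nu=\eta(p-u),\qquad \ct(\bb_q)-\nu=\eta(v-q),
\end{equation}
where $\eta=1$ in I and $\eta=1/n$ in II.

\begin{lemma}\label{boxes}
Consider either quadrant.
\begin{enumerate}
\item[(i)] At the point $(u,v)$, every resonant box $b$ satisfies $b\geq\ba_{\lceil u\rceil}$ or $b\geq\bb_{\lceil v\rceil}$.
\item[(ii)] At an integral point $(p,q)$, let $b$ be $\ba_p$ or $\bb_q$. Then $b$ is the only resonant box in $[b]$, and no other plane partition has the same multiset of contents as $[b]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $(i,j,l)$ be resonant. In the coordinates I this means
\begin{equation}\label{resI}
l-j+(i-j)n=u.
\end{equation}
If $i\leq j$, then $l\geq u$. If $i>j$, then $j\geq n-u=v$ and $i\geq j+1$.

In the coordinates II it means $j-i=u+rn$, where $r=j+1-l$. If $r\geq0$, then $j\geq u$ and $l=i+u+1+r(n-1)\geq u+1$. If $r<0$, then $l\geq2$ and $i\geq n-u=v$.

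(ii) The boxes $\ba_p$ and $\bb_q$ are incomparable, so the first assertion follows from (i). A plane partition $\pi$ with the same multiset of contents as $[b]$ contains a resonant box. By (i) it contains $[\ba_p]$ or $[\bb_q]$. If it contains $[b]$, then it equals $[b]$. It therefore suffices to find, in each of the two bricks, a content that does not occur in the other.

In I we have $p\geq3$ and $q\geq1$. The contents of $[\ba_p]$ are $0,\dots,p$. Those of $[\bb_q]$ are $in-j(n+1)$ with $i\leq q+1$ and $j\leq q$. The content $-(n+1)$ occurs only in $[\bb_q]$. The content $1$ occurs only in $[\ba_p]$, because $in-j(n+1)=1$ forces $j\equiv-1\pmod n$, and so $j\geq n-1>q$.

In II we have $p,q\geq2$. Multiply all contents by $n$. Those of $[\ba_p]$ become $nl-(n-1)j$ with $j\leq p$ and $l\leq p+1$. Those of $[\bb_q]$ become $nl-i$ with $i\leq q$ and $l\leq2$. The value $-(n-1)$ is less than $-q$, so it occurs only in $[\ba_p]$. The value $-1$ occurs only in $[\bb_q]$, because $nl-(n-1)j=-1$ forces $j\geq n-1>p$.
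\end{proof}

In the quadrant II, the last step needs both $p\geq2$ and $q\geq2$. This is why the continuous series (d) survives on the boundary of that quadrant.

\begin{proposition}\label{quadrant}
Let $(u_0,v_0)$ be a nonintegral point of either quadrant, and put $p=\lceil u_0\rceil$ and $q=\lceil v_0\rceil$. Set
\[
d=\begin{cases}
|\ba_p|&\mbox{if }v_0\in\Z,\\
|\bb_q|&\mbox{if }u_0\in\Z,\\
\min(|\ba_p|,|\bb_q|)&\mbox{otherwise.}
\end{cases}
\]
Then $G_d$ is not positive semidefinite at $(u_0,v_0)$.
\end{proposition}

\begin{proof}
Call $\ba_p$ \emph{fixed} if $u_0=p$, and \emph{moving} otherwise. Do the same for $\bb_q$, using $v_0$. Thus $d$ is the least volume of a moving box. Let $\Sigma$ be the set of $(u,v)$ with $u>p-1$ and $v>q-1$ at which the fixed box, if there is one, is resonant and the moving boxes are not. By \eqref{walls}, $\Sigma$ is a union of two open intervals or of four open rectangles, possibly unbounded. It lies in the quadrant.

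At a point of $\Sigma$, a resonant box that lies above a moving box lies strictly above it, and so has volume greater than $d$. By Lemma \ref{boxes}(i), a plane partition of size $d$ therefore contains a resonant box if and only if it contains a fixed box. So $r_d$ is constant on $\Sigma$. By Corollary \ref{rank} and Lemma \ref{linalg}(i), the signature of $G_d$ is constant on each component of $\Sigma$.

Consider the path
\[
(u(t),v(t))=(p+t(p-u_0),\;q+t(q-v_0)),\qquad t\geq-1.
\]
It starts at $(u_0,v_0)$ and lies in $\Sigma$ for $t\neq0$. For $t>0$ it lies in the component that contains one of the integral points $(p+1,q)$, $(p,q+1)$, $(p+1,q+1)$. That point is unitary, so $G_d(t)\geq0$ for $t>0$. Suppose that $G_d(-1)\geq0$. Then $G_d(t)\geq0$ for all $t$ near $0$.

Lift the path analytically to $\mathcal P'$ near $t=0$. Let $b$ be a moving box of volume $d$. By Lemma \ref{boxes}(ii) and Theorem \ref{factor}(i), there is a $g\in\Lambda_d$ for which $g([b])$ is an algebraically simple eigenvalue at $t=0$. The corresponding spectral projection is analytic in $t$, has rank one, and commutes with $T(t)$. Over $\C\{t\}$, the matrix $T(t)$ thus has a direct summand of size one, with entry
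\[
\prod_{b'\in[b]}(\nu-\ct(b')).
\]
By Lemma \ref{boxes}(ii), only the factor with $b'=b$ vanishes at $t=0$. By \eqref{walls}, it has a simple zero. Since $C_d$ is invertible, $t$ is an elementary divisor of $G_d(t)=C_d(t)T(t)$. This contradicts Lemma \ref{linalg}(ii).
\end{proof}

\begin{proposition}\label{all}
Suppose that $(\nu,s)$ satisfies \eqref{domain} and that $\W_{c,\lambda}$ is unitary.
\begin{enumerate}
\item[(i)] If $\nu>2$, then either $\nu\in\Z$ and $s\geq0$, or $(\nu,s)$ is an integral point of the quadrant I.
\item[(ii)] If $\nu<2$, then case (d) or (e) of Theorem \ref{main} holds.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) If $s<0$, write $s=-1/(n(n+1))$ with $n>0$. By \eqref{domain} we have $n>\nu$. The point lies in the quadrant I, and Proposition \ref{quadrant} applies.

Now let $s\geq0$ and suppose that $\nu\notin\Z$. Put $p=\lceil\nu\rceil$ and $d=p+1$. In the coordinates I, choose an integer $q\geq1$ with $|\bb_q|>d$. Let $s_0<0$ be the value of $s$ at $(u,v)=(\nu,q)$. By Proposition \ref{quadrant}, $G_d$ is not positive semidefinite at $(\nu,s_0)$.

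Keep $\nu$ fixed and let $s$ vary over $[s_0,\infty)$. For $s\neq0$, every resonant box lies above $(0,0,p)$ or $\bb_q$, by Lemma \ref{boxes}(i) and \eqref{height}. The box $(0,0,p)$ itself is not resonant. So no resonant box has volume at most $d$. By Corollary \ref{rank} and Lemma \ref{zero}, $G_d$ is invertible on the whole half-line. It is therefore nowhere positive semidefinite on it, a contradiction.

(ii) Let $1<\nu<2$. We extend the coordinates I to all points with $s<0$, where $v>0$. We extend the coordinates II to all points with $s\geq4$ by choosing $0<x\leq1/2$, so that $u,v>0$ and $n\geq2$. For $0<s<4$ the number $x$ is not real.

In weight six, the Gram determinant of the Virasoro vacuum module is a positive multiple of $c^4(5c+22)^2(2c-1)(7c+68)$. So $G_6$ is not positive semidefinite when $0<c<1/2$. This excludes the points with $s<0$ and $v\leq1$, since there
\[
c=(\nu-1)\left(1-\frac{\nu(\nu+1)}{n(n+1)}\right)\leq\frac{2(\nu-1)}{\nu+2}<\frac12.
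\]

Let $\Omega$ be the set of points with $1<\nu<2$ that satisfy one of the conditions
\[
s<0\mbox{ and }v>1;\qquad 0\leq s<4;\qquad s\geq4\mbox{ and }\min(u,v)<1.
\]
For each $\nu$ these conditions define an interval of $s$ containing $[0,4)$. So $\Omega$ is connected. We claim that $G_6$ is invertible on $\Omega$.
\begin{itemize}
\item If $s=0$, this is Lemma \ref{zero}.
\item If $s<0$, let $(i,j,l)$ satisfy \eqref{resI}. Since $u\notin\Z$, we have $i\neq j$. For $i<j$ we get $j\geq1$ and $l>3$. For $i>j$ we get $j\geq v>1$. In both cases the volume exceeds six.
\item If $s>0$, a resonant box has $l\geq2$ and $(i,j)\neq(0,0)$. If its volume is at most six, it is $(0,1,2)$ or $(1,0,2)$. Then $x$ is real, and $u=1$ or $v=1$. Since $u+v\geq2$, we get $\min(u,v)=1$, so the point is not in $\Omega$.
\end{itemize}
The set $\Omega$ contains the point $(\nu,s)=(5/4,0)$, where $c=1/4$. Hence
\begin{equation}\label{Omega}
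G_6\mbox{ is not positive semidefinite at any point of }\Omega.
\end{equation}

There remain the points with $s\geq4$ and $u,v\geq1$. If $u,v>1$, then Proposition \ref{quadrant} gives case (e). If $u=1$, we have case (d) with $k=-2-v$. If $v=1$, the triples \eqref{triples} agree up to order for $m=1$ and $k=-2-1/u$, which is again case (d).
\end{proof}

\begin{proposition}\label{line}
If $c>0$ and $\W_{c,0}$ is unitary, then $c$ is an even integer.
\end{proposition}

\begin{proof}
We identify the line $\lambda=0$ with $W_\infty$, for which the result is also contained in [KL]. At $k=+\infty$, the commutant in Lemma \ref{coset} is generated by $2m$ free bosons with $\phi_i^+(z)\phi_j^-(w)\sim\delta_{i,j}(z-w)^{-2}$. The model of $(2m,0)$ constructed there is
\[
L=\sum_i\phi_i^+\phi_i^-,\qquad W=\pm\frac1{\sqrt6}\sum_i(\phi_i^+\ptl\phi_i^--\ptl\phi_i^+\,\phi_i^-).
\]
The fields $\sum_i\phi_i^+\ptl^r\phi_i^-$ give the standard representation of the Lie algebra $W_\infty$ at level $-m$. In the notation of [X], this Lie algebra is $\widehat{gl}(\vec\ell,\mathbb A)$ with matrix size one and $\vec\ell=(1)$.

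Let $\mathcal V_\chi$ be its vacuum module at level $\chi$. The same linear combinations of generating fields and their derivatives define $L,W\in\mathcal V_\chi$. Their moments are polynomials in $\chi$, and agree with those of $\W(-2\chi,0)$ for all negative integers $\chi$. So they form a model of $(-2\chi,0)$ for every $\chi$.

These two fields generate $\mathcal V_\chi$. Indeed, $W_{-1}$ sends the generating field of operators of order $r$ to a nonzero multiple of that of order $r+1$, modulo fields of lower order. The character of $\mathcal V_\chi$ equals that of $\W(c,0)$. By Theorem 1.1 of [X], $\mathcal V_\chi$ is irreducible for $\chi\notin\Z$. So all Gram matrices of $\W(c,0)$ are invertible if $u=c/2$ is not an integer.

Suppose that $\W_{c,0}$ is unitary for such a $u$. Put $p=\lceil u\rceil$ and $d=(p+1)(p+2)$. The Gram matrices of weight at most $d$ are positive definite at $(c,0)$, and hence at all nearby real points. In the coordinates II, the point $(u,v)$ tends to $(c,\lambda)=(2u,0)$ as $v\to\infty$. So $G_d\geq0$ at $(u,v)$ for large integers $v$. If $u>1$, this contradicts Proposition \ref{quadrant}. If $u<1$, then $d=6$ and it contradicts \eqref{Omega}.
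\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The listed algebras are unitary by Proposition \ref{propa}, Lemma \ref{coset} and Proposition \ref{propd}. There are no others by Lemma \ref{crit} and Propositions \ref{all} and \ref{line}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{WN}]
For $c\geq N-1$, unitarity is Proposition \ref{propa}. For $n>N$ it is the unitarity of the discrete series [ACL]. For $n=N$ we have $c=0$, and the simple algebra is one-dimensional.

Conversely, let $\W_\ell(sl_N)$ be unitary with $c\neq0$. Then $c>0$, so $(N,s)$ satisfies \eqref{domain}, and $\alpha\neq0$ in Lemma \ref{free}. The images of $L$ and $W$ in $\W_\ell(sl_N)$ form a model of \eqref{nus}. They are Hermitian by the argument following Lemma \ref{crit}. Hence $\W_{c,\lambda}$ is unitary. By Proposition \ref{all}(i), either $s\geq0$ or $s=-1/(n(n+1))$ for an integer $n>N$. These are the stated values of $c$.
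\end{proof}

\vspace{0.5cm}
\noindent{\Large\bf References}

\begin{description}
\item[{[ACHMP]}] N. Afkhami-Jeddi, K. Colville, T. Hartman, A. Maloney and E. Perlmutter, Constraints on higher spin CFT$_2$, {\it J. High Energy Phys.} (2018), no. 5, 092.

\item[{[ACL]}] T. Arakawa, T. Creutzig and A. Linshaw, $W$-algebras as coset vertex algebras, {\it Invent. Math.} {\bf 218} (2019), 145--195.

\item[{[BH]}] J. Bj\"ornsson and S. Hwang, On the unitarity of gauged non-compact WZNW strings, {\it Nucl. Phys.} {\bf B797} (2008), 464--498.

\item[{[CKLW]}] S. Carpi, Y. Kawahigashi, R. Longo and M. Weiner, From vertex operator algebras to conformal nets and back, {\it Mem. Amer. Math. Soc.} {\bf 254} (2018), no. 1213.

\item[{[CTW]}] S. Carpi, Y. Tanimoto and M. Weiner, Unitary representations of the $\W_3$-algebra with $c\geq2$, {\it Transform. Groups} {\bf 28} (2023), 561--590.

\item[{[DPL]}] L. Dixon, M. Peskin and J. Lykken, $N=2$ superconformal symmetry and $SO(2,1)$ current algebra, {\it Nucl. Phys.} {\bf B325} (1989), 329--355.

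\item[{[FJMM]}] B. Feigin, M. Jimbo, T. Miwa and E. Mukhin, Quantum toroidal $gl_1$-algebra: plane partitions, {\it Kyoto J. Math.} {\bf 52} (2012), 621--659.

\item[{[FB]}] E. Frenkel and D. Ben-Zvi, {\it Vertex Algebras and Algebraic Curves}, 2nd ed., Amer. Math. Soc., Providence, 2004.

\item[{[FKRW]}] E. Frenkel, V. Kac, A. Radul and W. Wang, $\W_{1+\infty}$ and $\W(gl_N)$ with central charge $N$, {\it Commun. Math. Phys.} {\bf 170} (1995), 337--357.

\item[{[FGZ]}] I. Frenkel, H. Garland and G. Zuckerman, Semi-infinite cohomology and string theory, {\it Proc. Natl. Acad. Sci. USA} {\bf 83} (1986), 8442--8446.

\item[{[FQS]}] D. Friedan, Z. Qiu and S. Shenker, Details of the non-unitarity proof for highest weight representations of the Virasoro algebra, {\it Commun. Math. Phys.} {\bf 107} (1986), 535--542.

\item[{[GG]}] M. Gaberdiel and R. Gopakumar, Triality in minimal model holography, {\it J. High Energy Phys.} (2012), no. 7, 127.

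\item[{[GKO]}] P. Goddard, A. Kent and D. Olive, Unitary representations of the Virasoro and super-Virasoro algebras, {\it Commun. Math. Phys.} {\bf 103} (1986), 105--119.

\item[{[K]}] V. Kac, {\it Infinite Dimensional Lie Algebras}, 3rd ed., Cambridge University Press, 1990.

\item[{[KL]}] V. Kac and J. Liberati, Unitary quasi-finite representations of $W_\infty$, {\it Lett. Math. Phys.} {\bf 53} (2000), 11--27.

\item[{[KR]}] V. Kac and A. Radul, Quasifinite highest weight modules over the Lie algebra of differential operators on the circle, {\it Commun. Math. Phys.} {\bf 157} (1993), 429--457.

\item[{[Li]}] H. Li, Symmetric invariant bilinear forms on vertex operator algebras, {\it J. Pure Appl. Algebra} {\bf 96} (1994), 279--297.

\item[{[L]}] A. Linshaw, Universal two-parameter $\W_\infty$-algebra and vertex algebras of type $\W(2,3,\dots,N)$, {\it Compos. Math.} {\bf 157} (2021), 12--82.

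\item[{[MO]}] D. Maulik and A. Okounkov, Quantum groups and quantum cohomology, {\it Ast\'erisque} {\bf 408} (2019).

\item[{[M]}] S. Mizoguchi, Non-unitarity theorem for the $A$ type $W_n$ algebra, {\it Phys. Lett.} {\bf B231} (1989), 112--118.

\item[{[Pe]}] E. Perlmutter, Bounding the space of holographic CFTs with chaos, {\it J. High Energy Phys.} (2016), no. 10, 069.

\item[{[Pr]}] T. Proch\'azka, $\W$-symmetry, topological vertex and affine Yangian, {\it J. High Energy Phys.} (2016), no. 10, 077.

\item[{[SV]}] O. Schiffmann and E. Vasserot, Cherednik algebras, $W$-algebras and the equivariant cohomology of the moduli space of instantons on $\mathbb A^2$, {\it Publ. Math. Inst. Hautes \'Etudes Sci.} {\bf 118} (2013), 213--342.

\item[{[T]}] A. Tsymbaliuk, The affine Yangian of $gl_1$ revisited, {\it Adv. Math.} {\bf 304} (2017), 583--645.

\item[{[X]}] X. Xu, Representations of centrally-extended Lie algebras over differential operators and vertex algebras, arXiv preprint, November 2004.
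\end{description}

\end{document}
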